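\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,esint,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\En}{\mathcal E}
\newcommand{\Ha}{\mathcal H^1}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dv}{div}
\title{Global Weak Solutions and Eventual Regularity for the One-Phase Muskat Problem with Surface Tension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a Leray-type theorem for the two-dimensional periodic one-phase Muskat problem with gravity and surface tension. The initial fluid may occupy the region below any graph of bounded variation, or any connected Lipschitz domain, and no smallness is assumed. We construct a global weak solution whose free boundary consists, at almost every time, of $H^{5/2}$ arcs up to a set of length zero. After a time bounded by a multiple of the initial excess energy, the boundary is a smooth graph which flattens exponentially fast. We also prove weak-strong uniqueness.

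The main ingredient is an $\eps$-regularity estimate which involves the pressure on only one side of the interface. It requires no bound on the slope, the arc-chord constant or the thickness of the fluid. We combine it with a variational scheme that keeps the fluid connected.
\end{abstract}

\section{Introduction}

Many interface problems in fluid dynamics reduce to a nonlocal quasilinear parabolic equation
\[
\partial_tf+\mathcal A_s[\nabla f]f=\mathcal N(f),
\]
where $\mathcal A_s$ has order $s$ and the Lipschitz norm of $f$ is invariant under scaling. Chen, Hu and Q.-H.~Nguyen \cite{CHN} developed Schauder estimates for such equations. They deduced critical well-posedness for the Muskat equation with surface tension and for the Peskin problem. In their theorems the datum is close in a critical norm to a smooth profile, and for global existence that profile is an equilibrium.

In this paper we ask what happens to an arbitrary interface. The interface may then turn over, two parts of it may collide, and a thin neck of fluid may pinch off. The natural a priori bound is the energy, which is supercritical. For the Navier--Stokes equations, Leray \cite{Leray} met the same situation by constructing weak solutions that are regular at almost every time and at all large times. We prove a theorem of this kind for the Muskat problem with surface tension and a single fluid.

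\subsection{The one-phase Muskat problem with surface tension}

Let $\T=\R/\mathbb Z$ and $\Sigma=\T\times\R$, with points $z=(x,y)$. The fluid occupies a domain $\Omega(t)$ which differs from $E_\infty=\{y<0\}$ by a bounded set. After rescaling, the equations read
\begin{equation}\label{mus}
\begin{cases}
u=-\nabla p,\quad \dv u=0&\text{in }\Omega(t),\\
p=\kappa+\varrho y,\quad v_n=u\cdot n&\text{on }\partial\Omega(t),\\
u\to0&\text{as }y\to-\infty,
\end{cases}
\end{equation}
where
\begin{itemize}
\item $n$ is the outer normal, $\kappa=\dv n$ is the curvature and $v_n$ is the normal velocity;
\item $\varrho>0$ is a fixed constant, which measures gravity against surface tension;
\item $q=p-\varrho y$ is the pressure.
\end{itemize}
For $\Omega(t)=\{y<f(t,x)\}$ this is the third order equation
\begin{equation}\label{graph}
\partial_tf+G(f)\big(\varrho f-\partial_x\sigma(\partial_xf)\big)=0,\qquad \sigma(a)=\frac a{\sqrt{1+a^2}},
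\end{equation}
where $G(f)$ is the Dirichlet--Neumann operator. Write $P(E)$ for the perimeter of $E$ and $\chi_\infty$ for the indicator function of $E_\infty$, and set
\[
\En(E)=P(E)+U(E),\qquad U(E)=\varrho\int_{E\triangle E_\infty}|y|,\qquad M(E)=\int(\chi_E-\chi_\infty).
\]
Then $\En(E)\ge1=\En(E_\infty)$. Smooth solutions preserve $M$ and satisfy $\frac d{dt}\En=-\int_{\Omega(t)}|u|^2$.

Classical solutions of Hele-Shaw problems with surface tension go back to Duchon and Robert \cite{DR}, Constantin and Pugh \cite{CP}, and Escher and Simonett \cite{ES}. For the Muskat problem, H.~Q.~Nguyen \cite{Ng} proved local well-posedness in all subcritical Sobolev spaces. Critical and almost critical results for two fluids are in \cite{CHN,CHN2,Laz}. For one fluid, Dong and Kwon \cite{DK} recently obtained global solutions for small data, and they point out that the large data problem is open. Without surface tension, Dong, Gancedo and H.~Q.~Nguyen \cite{DGN} treated all periodic Lipschitz graphs. Their proof rests on a comparison principle, which \eqref{graph} does not have.

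Global smoothness should not be expected in general. Computations of Almgren \cite{Alm} indicate that surface tension can pinch off a neck. Collisions are known to occur in the problem without surface tension \cite{CCFG}.

Weak solutions have been built from the gradient flow structure found by Otto \cite{Otto}. See Chambolle and Laux \cite{CL} for one fluid, and Jacobs, Kim and M\'esz\'aros \cite{JKM} for two. Unless one assumes that no perimeter is lost in the approximation, the surface tension is expressed through a varifold, as in \cite{Abels}. These works give no regularity of the interface beyond finite perimeter.

The results closest to ours concern the two-phase Mullins--Sekerka flow. Julin, Morini, Ponsiglione and Spadaro \cite{JMPS} determined its long time behavior in two dimensions. Fusco, Julin and Morini \cite{FJM} proved eventual smoothness in three dimensions, under a bound on the limiting perimeter. For that flow the curvature is the trace of a Sobolev function on the whole ambient space, so the estimates of Sch\"atzle \cite{Sch} apply. In \eqref{mus} the pressure is controlled only inside the fluid, and this control degenerates where the fluid is thin.

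\subsection{Main results}

Let $\mathcal A$ be the class of connected open sets $E\subset\Sigma$ with Lipschitz boundary and with $E\triangle E_\infty$ bounded. We call $E_0$ \emph{admissible} if $M(E_0)=0$ and there are $E^j\in\mathcal A$ with
\[
|E^j\triangle E_0|\to0,\qquad \En(E^j)\to\En(E_0)<\infty .
\]
Up to a vertical translation, every set in $\mathcal A$ is admissible. By mollification, so is $\{y<f_0(x)\}$ for every $f_0\in BV(\T)$.

\begin{definition}\label{defweak}
A weak solution of \eqref{mus} with datum $E_0$ consists of
\begin{itemize}
\item sets $E(t)$ with $E(0)=E_0$, whose indicator functions satisfy $\chi-\chi_\infty\in C([0,\infty);L^1)$;
\item a field $u\in L^2((0,\infty)\times\Sigma)$ with $u=\chi u$;
\item a measurable family of nonnegative measures $V_t$ on $\Sigma\times\mathbb S^1$, with total mass $|V_t|$.
\end{itemize}
We require $\partial_t\chi+\dv u=0$ in distributions and, for almost every $t$,
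\begin{align}
&\int\chi\dv\xi=\int\xi\cdot\nu\,dV_t(z,\nu)&&\forall\,\xi\in C^1_c,\label{W1}\\
&\int(u+\varrho\chi e_2)\cdot\xi=-\int(\Id-\nu\otimes\nu):\nabla\xi\,dV_t&&\forall\,\xi\in C_c^1,\ \dv\xi=0,\label{W2}\\
&|V_t|+U(E(t))+\int_0^t\!\!\int|u|^2\le\En(E_0).\label{W3}
\end{align}
\end{definition}

A smooth solution is a weak solution, with $V_t$ the length measure on $\partial\Omega(t)$ and $\nu=n$.

A \emph{regular arc} of an open set $\Omega$ is a curve in $\partial\Omega$ which is, in some orthonormal frame, the graph of an $H^{5/2}$ function, and such that $\Omega$ contains a strip immediately below this graph. Our main result is as follows.

\begin{theorem}\label{main}
Let $E_0$ be admissible. Then \eqref{mus} has a weak solution with datum $E_0$ for which the following statements hold.

i) For almost every $t>0$, the set $E(t)$ agrees almost everywhere with an open set. Countably many regular arcs of that set cover $\Ha$-almost all of its reduced boundary.

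ii) There is a time
\[
T_*\le C\,(\En(E_0)-1)
\]
such that $E(t)=\{y<f(t,x)\}$ for all $t\ge T_*$. The function $f$ is a smooth solution of \eqref{graph} on $(T_*,\infty)\times\T$, it satisfies $|f|\le1$, and
\[
\|f(t)\|_{H^k}\le C_ke^{-(t-T_*)},\qquad t\ge T_*+1,\quad k\in\mathbb N .
\]
Here $C$ depends only on $\varrho$, and $C_k$ only on $\varrho$ and $k$.
\end{theorem}

The next theorem shows that Definition \ref{defweak} determines the classical dynamics.

\begin{theorem}\label{ws}
Let $\Omega^*(t)$, $0\le t\le T$, be a smooth solution of \eqref{mus} bounded by one closed curve, which need not be a graph. Then every weak solution with datum $\Omega^*(0)$ coincides with it on $[0,T]$.
\end{theorem}

Together the two theorems give the following dichotomy.

\begin{corollary}
A smooth solution as in Theorem \ref{ws}, with $M(\Omega^*(0))=0$, either breaks down no later than the time $C(\En(\Omega^*(0))-1)$, or exists for all time and converges exponentially to the flat state.
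\end{corollary}

\begin{remark}
The linear bound in ii) is optimal for large energy, as a bound on the time needed to reach $|f|\le 1$. Take $f_0(x)=h\psi(hx)-\int\psi$, where $0\le\psi\le1$ is a bump function and $h$ is large. Then $\En(E_0)\le Ch$. For any weak solution, the quantity $I(t)=\int\chi\min\{(y-1)_+,h\}^2$ satisfies
\[
|I'|\le2\sqrt I\,\|u\|_{L^2},\qquad I(0)\ge ch^2 .
\]
If $I(T)=0$, then $ch^2\le T\En(E_0)$ by \eqref{W3}. Hence $T\ge c\,\En(E_0)$.
\end{remark}

The proof of Theorem \ref{main} has three parts. The first is a regularity theory at a fixed time. We consider the part of the boundary that is visible from a segment inside the fluid. It may be a very irregular set, so we replace it by its semiconvex envelopes. An envelope bends upwards only where it touches the boundary. There its curvature equals the pressure, which can be estimated by integrating along the line of sight. This bounds the slope of all envelopes at once. Together with a balance of vertical forces, it shows that a connected fluid with small dissipation lies below a nearly flat graph.

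The second part is an approximation that obeys this theory. Two difficulties arise here.
\begin{itemize}
\item A small round drop dissipates very little, so small dissipation cannot exclude drops. We therefore minimize among connected sets. A neck may then collapse to a filament, which keeps its tension.
\item Theorem \ref{ws} needs the full dissipation in \eqref{W3}, while the usual comparison in a minimizing movement gives only half of it. We recover the other half by moving only a small fraction of the way towards each minimizer.
\end{itemize}
The relaxed perimeter behind the first point was studied in \cite{DMNP}. The filaments play the role of the dry set in the weak solutions of the thin film equation \cite{BF,BBD}.

In the third part, the energy inequality provides a time at which the dissipation is small. From that time on we continue with the classical small data solution.

\subsection{Some open extensions}

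1. \textbf{Hidden boundary.} Before $T_*$, the mass of $V_t$ may exceed the perimeter of $E(t)$. We do not exclude this, and the Young--Laplace law is asserted only in the form \eqref{W2}. We do not claim uniqueness after the first singularity, nor that every weak solution becomes smooth.

\smallskip\noindent
2. \textbf{Two fluids and three dimensions.} Our argument does not cover the two-phase equation of \cite{CHN}. There the curvature is a difference of two pressures, and the pressure behind the visible boundary is not controlled. The slope bound for the envelopes is also specific to curves.

\subsection{Organization of article}

Section \ref{sec2} contains the estimates at a fixed time. Theorem \ref{main} is proved in Section \ref{sec3}, and Theorem \ref{ws} in Section \ref{sec4}. The Appendix contains the small data theory and an interpolation inequality.

\section{Regularity estimates}\label{sec2}

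\subsection{Notations}

\begin{itemize}
\item \textit{Constants.} $C$ and $c$ may change from line to line and may depend on $\varrho$. We fix $\eps=10^{-2}$.
\item \textit{Coordinates.} $(x_1,x_2)$ denote arbitrary orthonormal coordinates on the plane covering $\Sigma$. A disc of radius $r$ is written $B_r$, and $\fint$ is an average.
\item \textit{Sets of finite perimeter.} $\partial^*E$ is the reduced boundary. We refer to \cite{Mag} for the basic theory.
\end{itemize}

The following definition lists the properties of our approximate solutions at a fixed time.

\begin{definition}\label{conf}
Let $\Gamma\subset\Sigma$ be compact, and let $\Omega$ be a union of components of $\Sigma\setminus\Gamma$ with $\Omega\triangle E_\infty$ bounded. Let $V$ be a finite nonnegative measure on $\Gamma\times\mathbb S^1$, let $p\in C^1(\Sigma)$, and put $q=p-\varrho y$. A point $z\in\Gamma$ is accessible if $\Omega$ contains an open circular sector with vertex $z$ and angle $3\pi/4$.

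We call $(\Omega,\Gamma,V,p)$ a configuration if the following conditions hold.
\begin{itemize}
\item[(C1)] $\Omega\cup\Gamma$ is connected, and $\Ha(\Gamma)\le|V|$.
\item[(C2)] For every $\xi\in C_c^1$,
\[
\int\xi\cdot\nu\,dV=\int_\Omega\dv\xi,\qquad\int(\Id-\nu\otimes\nu):\nabla\xi\,dV=\int_\Omega\dv(q\xi).
\]
\item[(C3)] Every accessible point has a neighborhood in which $\Gamma$ is a single $C^2$ arc, $\Omega$ is exactly one side of this arc, and $\kappa=q$.
\end{itemize}
Its energy is $|V|+U(\Omega)$, and its dissipation is $D=\int_\Omega|\nabla p|^2$.
\end{definition}

By (C1), each horizontal circle below the top of $\Omega\cup\Gamma$ either meets $\Gamma$ or lies in $\Omega$. Therefore
\begin{equation}\label{top}
\Omega\cup\Gamma\subset\{y\le1+|V|+U(\Omega)/\varrho\}.
\end{equation}

\subsection{An $\eps$-regularity estimate}

Fix a configuration, a closed interval $I$ (possibly $I=\R$), and a number $h_0$ with $I\times\{h_0\}\subset\Omega$. Define the \emph{visible graph}
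\begin{equation}\label{vis}
g(x_1)=\inf\{x_2>h_0:(x_1,x_2)\notin\Omega\},\qquad x_1\in I,
\end{equation}
and set $g=+\infty$ outside $I$. This function is lower semicontinuous. The next lemma adapts the principle that convex envelopes inherit differential inequalities \cite{ALL}.

\begin{lemma}\label{env}
Let $\ell$ be a concave polynomial of degree at most two, with $\ell<g$ at the finite endpoints of $I$. For $N>|\ell''|$, let $g_N$ be the largest function below $\min\{g,\ell\}$ for which $g_N+\frac N2x_1^2$ is convex. Then $g_N\in C^{1,1}_{loc}$, $g_N\uparrow\min\{g,\ell\}$ as $N\to\infty$, and
\begin{equation}\label{envineq}
\big(\sigma(g_N')\big)'\le|q(x_1,g(x_1))|\,\mathbf 1_{\{g\le\ell\}}\qquad\text{almost everywhere.}
\end{equation}
\end{lemma}

\begin{proof}
The function $\min\{g,\ell\}$ is lower semicontinuous and bounded below by a parabola. This gives the convergence.

Suppose that $g_N(a)=g(a)$. Then $a$ is interior to $I$, and a parabola touches $g$ from below at $a$. Near $a$, the region between the line $x_2=h_0$ and this parabola lies in $\Omega$. So $(a,g(a))$ is accessible. By (C3), near this point $\Gamma$ is a $C^2$ graph tangent to the parabola, with $\Omega$ below it. Hence $g$ coincides with that graph near $a$, and
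\[
(\sigma(g'))'(a)=-q(a,g(a)).
\]

Now consider the upper symmetric second derivative of $g_N$.
\begin{itemize}
\item On the closed set $\{g_N=g\}$ it is at most $g''$, which is locally bounded there.
\item On $\{g_N=\ell\}$ it is at most $\ell''\le0$.
\item Elsewhere it equals $-N$, since a convex envelope is locally affine off its contact set.
\end{itemize}
Thus $g_N$ is locally semiconcave. As it is also semiconvex, it belongs to $C^{1,1}_{loc}$. Since $g_N'=g'$ on $\{g_N=g\}$, the same list gives \eqref{envineq}.
\end{proof}

\begin{lemma}\label{loc}
There is an absolute constant $\delta_0>0$ with the following property. Let $0<r\le\frac1{10}$. Suppose that the origin is not in $\Omega$, that $Q=[-3r,3r]\times[-r,-\eps^2r]\subset\Omega$, and that
\begin{equation}\label{small}
r\Big|\fint_Qq\Big|+r\|\nabla q\|_{L^2(\Omega\cap B_{4r})}\le\delta_0 .
\end{equation}
Let $g$ be given by \eqref{vis} with $I=[-3r,3r]$ and $h_0=-r$. Then on $[-\frac r{10},\frac r{10}]$ the function $g$ is $C^2$, and
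\[
|g'|\le\tfrac1{20},\qquad(\sigma(g'))'=-q(x_1,g(x_1)).
\]
\end{lemma}

\begin{proof}
We use only (C3), so by scaling we may take $r=1$. Apply Lemma \ref{env} with $\ell=\eps(1-x_1^2)$ and $N\ge1$. Note that $g\ge-\eps^2$, so $\ell<g$ for $|x_1|\ge1.1$.

If $|a|\ge2$, the parabola $\ell(x_1)-(\frac12-\eps)(x_1-a)^2$ lies below $\ell$ everywhere, and below $-\eps^2$ on $[-1.1,1.1]$. Hence $g_N(a)=\ell(a)$. In particular $g_N'(\pm2)=\mp4\eps$.

Where $g\le\ell$ we have
\[
|q(x_1,g(x_1))|\le|q(x_1,-\tfrac12)|+\int_{-1/2}^{g(x_1)}|\partial_2q|\,dx_2 ,
\]
and the segment of integration lies in $\Omega\cap B_4$. By the trace and Poincar\'e inequalities on $Q$, the right-hand side of \eqref{envineq} has integral at most $C\delta_0$. Integrating \eqref{envineq} over $[-2,x_1]$ and over $[x_1,2]$, we obtain
\[
|\sigma(g_N')|\le4\eps+C\delta_0\qquad\text{on }[-2,2].
\]
For small $\delta_0$ this gives $|g_N'|\le5\eps=\frac1{20}$. Letting $N\to\infty$, we see that $\min\{g,\ell\}$ has the same Lipschitz constant on $[-2,2]$.

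Since $g(0)\le0$, we have $\min\{g,\ell\}\le\frac58\eps<\ell$ on $[-\frac18,\frac18]$. So $g$ itself is $\frac1{20}$-Lipschitz there. The interior points of its graph are therefore accessible, and (C3) completes the proof.
\end{proof}

\subsection{Configurations with small dissipation}

The constants in the next proposition do not depend on the energy.

\begin{proposition}\label{gap}
Let $(\Omega,\Gamma,V,p)$ be a configuration with $D<\infty$, and let $m=\min_\Gamma y$.

i) We have $0\le M(\Omega)-m\le C(\sqrt D+D)$.

ii) There is $\delta_1=\delta_1(\varrho)>0$ such that, if $D\le\delta_1$, then $\Omega=\{y<g(x)\}$ for some $g\in C^2(\T)$ with
\[
\|g-M(\Omega)\|_{H^2}\le C\sqrt D .
\]
\end{proposition}

\begin{proof}
We work in the coordinates $(x,y)$. The half-cylinder $\{y<m\}$ lies in $\Omega$. Put
\[
A=|\Omega\cap\{y>m\}|=M(\Omega)-m,\qquad\bar q=\int_\T q(x,m)\,dx,\qquad\bar p=\bar q+\varrho m .
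\]
The trace and Poincar\'e inequalities give
\begin{equation}\label{tr}
\|p(\cdot,y)-\bar p\|_{L^2(\T)}\le C\sqrt D,\qquad m-1\le y\le m .
\end{equation}
Let $g$ be the visible graph with $I=\R$ and $h_0=m-1$. It is periodic, $g\ge m$, and $\int_\T(g-m)\le A$. Moreover,
\begin{equation}\label{qg}
q(x,g(x))=\bar q-\varrho(g(x)-m)+e(x),\qquad|e(x)|\le|p(x,m)-\bar p|+\int_m^{g(x)}|\partial_yp|\,dy .
\end{equation}

\textbf{Step 1: Balance of vertical forces.}
In the second identity of (C2), take $\xi=\zeta(y)e_2$ with $\zeta=1$ near $[m,\max_\Gamma y]$. The left-hand side vanishes. The right-hand side equals $\bar q+\int_{\Omega\cap\{y>m\}}(\partial_yp-\varrho)$. Hence
\begin{equation}\label{force}
|\bar q-\varrho A|\le\sqrt{AD}.
\end{equation}

\textbf{Step 2: The lowest point.}
We claim that $\bar q\le C(\sqrt D+D)$. We may assume that $\bar q>0$ and that $(0,m)\in\Gamma$.

Let $r=c_1/(1+\bar q+D)$, and take $(0,m)$ as the origin in Lemma \ref{loc}. By \eqref{tr}, the left-hand side of \eqref{small} is at most $r\bar q+C\sqrt{rD}+Cr^2$. So the lemma applies if $c_1=c_1(\varrho)$ is small.

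Put $b=r/10$. We may also assume $4\varrho b^2\le1$. On $[0,b]$ we have $g\in C^2$ and $|g'|\le\frac1{20}$, and $g(0)=m$, $g'(0)=0$. By \eqref{tr} and \eqref{qg},
\[
\bar e:=\fint_0^b|e|\le C\sqrt{D/r}.
\]
Let $\bar g=\max_{[0,b]}(g-m)$. Integrating $(\sigma(g'))'=-q$, we find
\[
\sigma(g'(x))\le-\bar qx+b(\varrho\bar g+\bar e),\qquad0\le x\le b .
\]
Also $g'\le\sigma(g')+\sigma(g')_+$. It follows that $\bar g\le2b^2(\varrho\bar g+\bar e)$, so that $\varrho\bar g\le\bar e$. Therefore $g'(x)\le-\bar qx+4b\bar e$. Since $g(b)\ge g(0)$, we obtain
\[
\bar q\le8\bar e\le C\sqrt D\,(1+\bar q+D)^{1/2}.
\]
This proves the claim. Together with \eqref{force} it gives $A+|\bar q|\le C(\sqrt D+D)$, and i) follows.

\textbf{Step 3: The graph property.}
Let $D\le\delta_1\le1$. By \eqref{tr}, \eqref{qg} and Step 2,
\[
\int_\T|q(x,g(x))|\,dx\le|\bar q|+\varrho A+C\sqrt D+\sqrt{AD}\le C\sqrt D .
\]
Apply Lemma \ref{env} with a constant $\ell>\max_\Gamma y$. The function $\sigma(g_N')$ is periodic and vanishes somewhere, so \eqref{envineq} gives $|\sigma(g_N')|\le C\sqrt D$. Let $N\to\infty$. If $\delta_1$ is small, then $g$ is Lipschitz with constant $C\sqrt D\le\frac1{20}$.

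Every point of the graph of $g$ is thus accessible. By (C3), $g\in C^2(\T)$, and the set $\{y\le g(x)\}$ is relatively open in $\Omega\cup\Gamma$. It is also closed, so by (C1) it equals $\Omega\cup\Gamma$. Hence $\Omega=\{y<g\}$ and $\int_\T g=M(\Omega)$. Finally, \eqref{tr} and \eqref{qg} give
\[
\|g''\|_{L^2}\le2\|q(\cdot,g)\|_{L^2}\le C\sqrt D .\qedhere
\]
\end{proof}

\subsection{Configurations with bounded dissipation}

\begin{proposition}\label{comp}
Let $(\Omega_j,\Gamma_j,V_j,p_j)$ be configurations whose energies and dissipations are at most $K$. Suppose that $|\Omega_j\triangle E|\to0$. Then $E$ agrees almost everywhere with an open set $\Omega$, and countably many regular arcs of $\Omega$ cover $\Ha$-almost all of $\partial^*\Omega$.
\end{proposition}

\begin{proof}
In this proof constants may depend on $K$. We have $|M(\Omega_j)|\le2+K/\varrho$. So \eqref{top} and Proposition \ref{gap} i) give a number $H$ with $\Gamma_j\subset\{|y|\le H\}$ for all $j$. Put
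\[
\Omega_j'=\Omega_j\cap\{y>-H-1\},\qquad d_j=\operatorname{dist}(\cdot,\Sigma\setminus\Omega_j).
\]

\textbf{Step 1: Integration along normal segments.}
We use the coordinates from the proof of the Heintze--Karcher inequality in \cite{MR}, and omit the index $j$ in this step.

Let $\Gamma^a$ be the set of accessible points. It is a countable union of $C^2$ arcs, of total length at most $K$. For $z\in\Gamma^a$, let $\lambda(z)$ be the supremum of all $l$ such that $z-ln(z)\in\Omega'$ and $d(z-ln(z))=l$. Then $\lambda\le C$ and $\lambda\kappa\le1$.

A point of $\Gamma$ nearest to a point of $\Omega'$ is accessible. Hence the segments $\{z-ln(z):0<l<\lambda(z)\}$, which are disjoint, cover almost all of $\Omega'$. For integrable $F$ we thus have
\begin{equation}\label{rays}
\int_{\Omega'}F=\int_{\Gamma^a}\int_0^\lambda F(z-ln)(1-l\kappa)\,dl\,d\Ha(z).
\end{equation}

Put $e(z)=\int_0^\lambda|\nabla q(z-ln)|^2(1-l\kappa)\,dl$, so that $\int_{\Gamma^a}e\le C$. Recall that $q(z)=\kappa(z)$. Applying the Cauchy--Schwarz inequality separately for $\kappa\le0$ and $\kappa>0$, we get
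\begin{equation}\label{rayerr}
(1-l\kappa)\,|q(z-ln)-\kappa|\le(1+|1-\lambda\kappa|)\sqrt{\lambda e},\qquad0<l<\lambda .
\end{equation}
Since $\int_0^\lambda\kappa(1-l\kappa)\,dl=\frac12-\frac12(1-\lambda\kappa)^2$, it follows that
\[
\int_{\Omega'}q\le C-\frac14\int_{\Gamma^a}(1-\lambda\kappa)^2 .
\]

For a lower bound, use (C2) with $\xi=(y+H+1)_+e_2$, cut off above the level $H+1$. This Lipschitz field is smooth near $\Gamma$, so it is allowed by approximation. We obtain
\[
0\le\int(1-\nu_2^2)\,dV=\int_{\Omega'}\big(q+(y+H+1)\partial_yq\big)\le\int_{\Omega'}q+C .
\]
Combining the last two estimates and using \eqref{rayerr} once more, we conclude that
\begin{equation}\label{HK}
\int_{\Gamma^a}(\lambda\kappa)^2+\int_{\Omega'}|q|\le C .
\end{equation}

\textbf{Step 2: The open set.}
Let $\omega_j$ be the image under $\lambda$ of the measure $(1+\lambda|\kappa|)\Ha$ on $\Gamma^a_j$. By \eqref{HK} these measures are bounded. Along a subsequence, $\omega_j\rightharpoonup\omega$ on $[0,C]$ and $d_j\to d$ locally uniformly. Put $\Omega=\{d>0\}$.

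Let $0<\eta<1$ and $a>0$. By \eqref{rays}, the points with $0<d_j<\eta$ that lie on segments with $\lambda\le a$ have area at most
\begin{equation}\label{layer}
\int_{[0,a]}\min\{\eta,l\}\,d\omega_j(l).
\end{equation}
In particular $|\{0<d_j<\eta\}|\le C\eta$. This shows that $|E\cap\{d=0\}|=0$. Clearly $|\Omega\setminus E|=0$.

\textbf{Step 3: The arcs.}
Fix $a<\frac14$. Consider the compact set of pairs $(z,n)$ with $z\notin\Omega$, $|n|=1$ and $B_a(z-an)\subset\Omega$. Let $K_a$ be its projection to $\Sigma$.

Fix such a pair and choose $z_j\notin\Omega_j$ with $z_j\to z$. Use coordinates with origin $z_j$ and second axis $n$. If $r<\eps^2a/5$ and $j$ is large, the rectangle $Q$ of Lemma \ref{loc} lies in a disc of radius at least $a/2$ contained in $\Omega_j'$. By \eqref{HK}, $q_j$ is bounded in $H^1$ of that disc, and hence in $L^4$. Thus $|\fint_Qq_j|\le C_ar^{-1/2}$, and \eqref{small} holds for some small $r$ independent of $j$.

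Lemma \ref{loc} gives functions $g_j$ on $[-\frac r{10},\frac r{10}]$ with $|g_j'|\le\frac1{20}$. By the trace theorem, $(\sigma(g_j'))'$ is bounded in $H^{1/2}$. So $g_j$ is bounded in $H^{5/2}$, and a subsequence converges to a regular arc of $\Omega$.

If $(z',n')$ is a pair close to $(z,n)$, then the segment that descends from $z'$ to the level $x_2=-r$ lies in $\Omega$, apart from $z'$ itself. So $z'$ is on the same arc. By compactness, finitely many regular arcs cover $K_a$.

\textbf{Step 4: The remaining boundary.}
Let $O$ be a bounded open set whose closure does not meet $K_a$, and let $\eta<\min\{1,\operatorname{dist}(O,K_a)\}$. For large $j$, every normal segment that meets $O\cap\{0<d_j<\eta\}$ has $\lambda\le a$. Otherwise the base points of such segments would accumulate at a point of $K_a$ within distance $\eta$ of $O$. Hence \eqref{layer} gives
\[
|O\cap\{0<d<\eta\}|\le\int_{[0,a]}\min\{\eta,l\}\,d\omega(l)\le\eta\,\omega((0,a]).
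\]
The functions $\min\{d/\eta,1\}$ converge to $\chi_\Omega$ in $L^1_{loc}$ as $\eta\to0$. So the perimeter of $\Omega$ in $O$ is at most $\omega((0,a])$. Therefore
\[
\Ha(\partial^*\Omega\setminus K_a)\le\omega((0,a]),
\]
and the right-hand side tends to zero with $a$.
\end{proof}

\section{Global weak solutions}\label{sec3}

\subsection{Reformulation}

Let $\mathbb H$ be the Hilbert space with norm
\[
\|\varphi\|_{\mathbb H}^2=\int_{\{|y|<1\}}\varphi^2+\int(1+y^2)|\nabla\varphi|^2+\sum_{k=2}^4\int|\nabla^k\varphi|^2 .
\]
It contains the constants and $C_c^\infty$, and it embeds in $C^2_b(\Sigma)$.

Fix $\tau\in(0,1)$. Let $\chi$ and $w$ take values in $[0,1]$ and differ from $\chi_\infty$ by integrable functions. Define
\begin{align*}
\mathsf a_\chi(\varphi,\zeta)&=\int\chi\nabla\varphi\cdot\nabla\zeta+\sqrt\tau\,\langle\varphi,\zeta\rangle_{\mathbb H},\\
W(\chi,w)&=\max_{\varphi\in\mathbb H}\Big\{\int(w-\chi)\varphi-\frac\tau2\mathsf a_\chi(\varphi,\varphi)\Big\}.
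\end{align*}
The functional $W$ replaces the squared Wasserstein distance in the scheme of \cite{Otto}. Its maximizer $\varphi$ satisfies
\begin{equation}\label{EL}
\tau\,\mathsf a_\chi(\varphi,\zeta)=\int(w-\chi)\zeta\quad\forall\zeta\in\mathbb H,\qquad W(\chi,w)=\frac\tau2\mathsf a_\chi(\varphi,\varphi).
\end{equation}
For fixed $w$, put $p[\chi]=\varphi+\frac\tau2|\nabla\varphi|^2\in C^1_b$. By \eqref{EL}, the map $\chi\mapsto p[\chi]$ is Lipschitz on bounded subsets of $\chi_\infty+L^1$. Testing each of two maximum problems with the maximizer of the other, we get
\begin{equation}\label{dW}
-\int p[\chi](\chi'-\chi)\le W(\chi',w)-W(\chi,w)\le-\int p[\chi'](\chi'-\chi).
\end{equation}
Finally, set
\[
J(F)=\En(F)+W(\chi_F,w),\qquad\mathsf e(w)=\inf_{F\in\mathcal A}J(F).
\]

\begin{proposition}\label{step}
There are a configuration $(\Omega,\Gamma,V,p)$ with $p=p[\chi_\Omega]$, and sets $G_j\in\mathcal A$, such that
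\[
|G_j\triangle\Omega|\to0,\qquad\En(G_j)\to|V|+U(\Omega),\qquad J(G_j)\to\mathsf e(w).
\]
\end{proposition}

\begin{proof}
In this proof constants may depend on $\tau$ and $w$. Put $K=\mathsf e(w)+1$.

\textbf{Step 1: Improving a minimizing sequence.}
A connected Lipschitz domain is a limit, in measure and in perimeter, of smooth connected domains. So we may start from a smooth $F\in\mathcal A$ with $J(F)\le K$. As in \eqref{top}, $F\subset\{y\le H\}$ for some $H=H(K)$.

Let $\Lambda_0$ bound $|p[\chi]|$ whenever $\|\chi-\chi_\infty\|_{L^1}\le2+K/\varrho+K$, and put $\Lambda=\Lambda_0+\varrho H+1$. Let $G$ minimize
\[
P(G)+\Lambda|G\setminus F|\qquad\text{among all sets }G\supset F .
\]
Intersecting with $\{y\le H\}$ does not increase the perimeter, so a minimizer exists and lies in that set. We have $|G\setminus F|\le K$. Hence \eqref{dW} gives $J(G)\le J(F)$.

Since $F$ is smooth, $P(F)\le P(F\cap G')+C_F|F\setminus G'|$ for every $G'$. Comparing $G$ with $G'\cup F$ and using the submodularity of the perimeter, we find
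\[
P(G)\le P(G')+(\Lambda+C_F)|G\triangle G'| .
\]
In the plane, a set with this property has $C^1$ boundary \cite[Chapters 21 and 28]{Mag}. A component of $G$ that does not contain $F$ could be removed, so $G$ is connected. Outward variations give
\begin{equation}\label{onesided}
\kappa\ge-\Lambda\qquad\text{on }\partial G,\text{ in the sense of distributions.}
\end{equation}

The boundary of $G$ consists of one curve that winds around $\Sigma$ and of the boundaries of finitely many holes. We fill every hole contained in $\{y<-\Lambda_0/\varrho\}$. By \eqref{dW} this does not increase $J$, and it preserves \eqref{onesided}. Each curve has length at most $K$, and $U(G)\le K$. So $\partial G$ now lies in a fixed compact set.

\textbf{Step 2: The limit.}
Let $G_j$ be a minimizing sequence improved in this way. The winding curve has length at least $1$ and total turning $0$. The boundary of a hole has total turning $-2\pi$, so by \eqref{onesided} its length is at least $2\pi/\Lambda$. Hence the number of curves is bounded. By \eqref{onesided} again, so is the total variation of their tangent angles.

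By Helly's theorem, along a subsequence the curves converge uniformly and their tangents converge almost everywhere. The limits are finitely many closed curves $\gamma_i$, parametrized by arc length, with $\gamma_i'\in BV$ and with normals $n_i$.

Let $\Gamma$ be the union of their images. Let $V$ be the sum of the images of $ds$ under the maps $(\gamma_i,n_i)$. Along a further subsequence, $G_j$ converges in measure to a union $\Omega$ of components of $\Sigma\setminus\Gamma$. Every compact subset of $\Omega$ lies in $G_j$ for large $j$. The connected sets $\overline{G_j}$ converge to $\Omega\cup\Gamma$ in the Hausdorff distance.

This gives (C1), the first identity in (C2), and $\En(G_j)\to|V|+U(\Omega)$.

Let $\Phi_s$ be the flow of $\xi\in C_c^\infty$. Since $\Phi_s(G_j)\in\mathcal A$, letting $j\to\infty$ gives
\[
\int|\nabla\Phi_s\,\nu^\perp|\,dV+U(\Phi_s(\Omega))+W(\chi_{\Phi_s(\Omega)},w)\ge\mathsf e(w),
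\]
with equality at $s=0$. We differentiate at $s=0$, using \eqref{dW} and $|\Phi_s(\Omega)\triangle\Omega|=O(s)$. The result is the second identity in (C2).

\textbf{Step 3: Accessible points.}
Let $z$ be accessible. For almost every small $r$ and all large $j$, the set $G_j\cup B_r(z)$ belongs to $\mathcal A$. Comparing it with $G_j$, we obtain
\[
V(B_r(z)\times\mathbb S^1)\le\limsup_{j\to\infty}\Ha(\partial B_r(z)\setminus G_j)+Cr^2\le\frac{5\pi}4r+Cr^2 .
\]
Each parameter value that is mapped to $z$ contributes at least $2r$ to the left-hand side, for small $r$. Since $5\pi/4<4$, there is exactly one such value, say $z=\gamma(s_0)$.

For $\xi$ supported near $z$, (C2) now reads
\begin{equation}\label{curve}
\int\gamma'\cdot(\xi\circ\gamma)'\,ds=\int q(\gamma)\,\xi(\gamma)\cdot n\,ds .
\end{equation}
Concentrating $\xi$ at $z$ shows that $\gamma'$ has no jump at $s_0$. So near $z$ the set $\Gamma$ is a Lipschitz graph, traversed once by $\gamma$. Then \eqref{curve} says that $\gamma''=-q(\gamma)n$. Hence $\gamma$ is $C^2$ near $s_0$, and $\kappa=q$. By the first identity in (C2), $\chi_\Omega$ jumps from $1$ to $0$ across the arc in the direction $n$. This proves (C3).
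\end{proof}

\subsection{Proof of Theorem \ref{main}}

Write $\En_0=\En(E_0)$. If $\En_0=1$, then $E_0=E_\infty$ and there is nothing to prove. So assume $\En_0>1$.

\smallskip\noindent
\textbf{Step 1: The approximating sequence.}
Let $h=\tau^2$ and $w_0=\chi_{E_0}$. Given $w_k$, let $(\Omega_k,\Gamma_k,V_k,p_k)$ be the configuration of Proposition \ref{step} for $w=w_k$. Let $\chi_k$ be the indicator function of $\Omega_k$, and let $\varphi_k$ be the maximizer in $W(\chi_k,w_k)$. Set
\[
w_{k+1}=(1-\tau)w_k+\tau\chi_k,\qquad u_k=-\chi_k\nabla\varphi_k,\qquad\mathsf a_k=\mathsf a_{\chi_k}(\varphi_k,\varphi_k).
\]
By \eqref{EL},
\begin{equation}\label{cont}
\int(w_{k+1}-w_k)\zeta=-h\,\mathsf a_{\chi_k}(\varphi_k,\zeta)=h\int u_k\cdot\nabla\zeta-h\sqrt\tau\,\langle\varphi_k,\zeta\rangle_{\mathbb H}.
\end{equation}

\noindent
\textbf{Step 2: Uniform bounds.}
Since $w_{k+1}-\chi_k=(1-\tau)(w_k-\chi_k)$, we have
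\[
W(\chi_k,w_{k+1})=(1-\tau)^2W(\chi_k,w_k).
\]
Use the sets $G_j$ from step $k$ as competitors at step $k+1$. This gives
\[
\mathsf e(w_{k+1})\le\mathsf e(w_k)-(1-\tfrac\tau2)h\,\mathsf a_k .
\]
Admissibility of $E_0$ gives $\mathsf e(w_0)\le\En_0$. Therefore
\begin{equation}\label{disc}
|V_k|+U(\Omega_k)+\frac\tau2\mathsf a_k+\Big(1-\frac\tau2\Big)\sum_{i<k}h\,\mathsf a_i\le\En_0 .
\end{equation}

In the rest of this step and in Step 3, constants may depend on $\En_0$. From \eqref{EL}, \eqref{cont} and \eqref{disc} we obtain
\begin{equation}\label{equi}
\|w_k-\chi_k\|_{\mathbb H^*}\le C\sqrt\tau,\qquad\|w_l-w_k\|_{\mathbb H^*}\le C\sqrt{|l-k|h}.
\end{equation}
Since $\sqrt\tau\,\|\varphi_k\|^2_{\mathbb H}\le\mathsf a_k$, we also have
\begin{equation}\label{err}
\tau\|\varphi_k\|_{\mathbb H}\le C\tau^{1/4},\qquad\sum_{kh\le T}h\sqrt\tau\,\|\varphi_k\|_{\mathbb H}\le C\tau^{1/4}\sqrt{T+1}.
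\end{equation}
Now $\nabla p_k=(\Id+\tau\nabla^2\varphi_k)\nabla\varphi_k$. Writing $D_k$ for the dissipation, we deduce that
\begin{equation}\label{pu}
|\chi_k\nabla p_k+u_k|\le C\tau^{1/4}|u_k|,\qquad D_k\le(1+C\tau^{1/4})\,\mathsf a_k .
\end{equation}

\noindent
\textbf{Step 3: Existence.}
Let $\chi^\tau,u^\tau,V^\tau,D^\tau$ take the values $\chi_k,u_k,V_k,D_k$ on $[kh,(k+1)h)$.

The set $\{\chi_E-\chi_\infty:\En(E)\le\En_0\}$ is compact in $L^1$. On it, the distances of $L^1$ and $\mathbb H^*$ are therefore uniformly equivalent. By \eqref{equi} and the Arzel\`a--Ascoli argument, along a sequence $\tau\to0$ we have
\[
\|\chi^\tau(t)-\chi(t)\|_{L^1}\to0\qquad\text{for every }t\ge0 .
\]
The limit $\chi(t)=\chi_{E(t)}$ is continuous in $L^1$, and $E(0)=E_0$.

Along a subsequence, $u^\tau\rightharpoonup u$ in $L^2$, and $V^\tau_t\,dt\rightharpoonup V_t\,dt$ as Radon measures. The identity $u^\tau=\chi^\tau u^\tau$ passes to the limit. Summing \eqref{cont} and using \eqref{err}, we get $\partial_t\chi+\dv u=0$. The choice $\zeta=1$ gives $M(E(t))=0$.

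The identities \eqref{W1} and \eqref{W2} follow from (C2) and \eqref{pu}. To obtain \eqref{W3}, multiply \eqref{disc} by a nonnegative test function of time, integrate, and use lower semicontinuity. Thus $(E,u,V)$ is a weak solution.

\smallskip\noindent
\textbf{Step 4: Regularity at almost every time.}
Let $\underline D(t)=\liminf D^\tau(t)$ along the chosen sequence. We have $|V_k|\ge1$. So \eqref{disc}, \eqref{pu} and Fatou's lemma give
\begin{equation}\label{fatou}
\int_0^\infty\underline D(t)\,dt\le\En_0-1 .
\end{equation}
Whenever $\underline D(t)<\infty$, Proposition \ref{comp} applies to a subsequence of the configurations at time $t$. This proves i) for the solution of Step 3.

\smallskip\noindent
\textbf{Step 5: Eventual regularity.}
Let $0<\delta\le\delta_1$. By \eqref{fatou}, there is a time $T_*\le2(\En_0-1)/\delta$ at which $\underline D(T_*)<\delta$ and both \eqref{W1} and \eqref{W3} hold. By Proposition \ref{gap} ii),
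\[
E(T_*)=\{y<f_*(x)\},\qquad\int_\T f_*=0,\qquad\|f_*\|_{H^2}\le C\sqrt\delta ,
\]
where $C$ depends only on $\varrho$.

Fix $\delta=\delta(\varrho)$ so small that Lemma \ref{sd} applies to $f_*$. For $t>T_*$, replace the solution of Step 3 by the classical solution starting from $f_*$. The continuity equation persists, because $\chi$ is continuous at $T_*$. By \eqref{W1} we have $P(E(T_*))\le|V_{T_*}|$. Hence the energy identity for the classical solution extends \eqref{W3} to $t>T_*$.

The new weak solution satisfies i) and ii). This completes the proof of Theorem \ref{main}.\qed

\section{Weak-strong uniqueness}\label{sec4}

\subsection{Reformulation}

We use the relative entropy method of Fischer and Hensel \cite{FH}; see \cite{FHLS} for the Mullins--Sekerka flow. Constants in this section depend on the smooth solution.

Let $\chi^*$ be the indicator function of $\Omega^*$. Extend its potential $p^*$ smoothly to $[0,T]\times\Sigma$, so that it vanishes for large $y$. Put $q^*=p^*-\varrho y$.

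Since $\partial\Omega^*$ is a single curve, $-\nabla p^*$ has a stream function in $\Omega^*$ which decays exponentially as $y\to-\infty$. Extending it in the same way, we obtain a smooth divergence-free field $B$ with $B=-\nabla p^*$ in $\Omega^*$. By truncating the stream function, one sees that $B$ is allowed in \eqref{W2}.

Let $s$ be the signed distance to $\partial\Omega^*$, positive outside. Let $\xi=\beta(s)\nabla s$, where $\beta$ is smooth and even, has small support, and satisfies $\beta(0)=1$ and $0\le\beta(s)\le1-\min\{s^2,1\}$. For a weak solution with datum $\Omega^*(0)$, define
\begin{gather*}
R=\int(1-\xi\cdot\nu)\,dV_t,\qquad Z=\int|\chi-\chi^*|\min\{|s|,1\},\qquad v=u-\chi B,\\
N=\sup\Big\{\int(\chi-\chi^*)\zeta:\ \zeta\in W^{1,\infty},\ \|\nabla\zeta\|_{L^2}\le1\Big\}.
\end{gather*}
The two continuity equations give
\begin{equation}\label{diff}
(\partial_t+B\cdot\nabla)(\chi-\chi^*)=-\dv v .
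\end{equation}
Since $\chi-\chi^*\in L^1$ and $v\in L^2$, we may test \eqref{diff} with bounded Lipschitz functions whose gradients are square integrable. Transporting $\zeta$ by the flow of $B$ gives the second inequality below. Taking for $\zeta$ a truncation of $s$ gives the first:
\begin{equation}\label{ZN}
Z(t)\le CN(t),\qquad N(t)\le C\int_0^t\|v\|_{L^2}.
\end{equation}

\subsection{Proof of Theorem \ref{ws}}

\textbf{Step 1: The relative energy.}
By \eqref{W1},
\[
F:=|V_t|+U(E(t))-\En(\Omega^*(t))-\int(\chi-\chi^*)p^*=R+\int(\chi-\chi^*)(\dv\xi-q^*).
\]
The function $\dv\xi-q^*$ vanishes on $\partial\Omega^*$. For large $|y|$ it has the sign of $y$, and $(\chi-\chi^*)y\ge0$ there. Hence
\begin{equation}\label{RF}
R\le F+CZ .
\end{equation}

\noindent
\textbf{Step 2: Its evolution.}
Let $\mathsf S$ be the symmetric part of $\nabla B$. We combine \eqref{W3}, the energy identity for $\Omega^*$, and \eqref{diff} tested with $p^*$. We then write $|u|^2=|v|^2+v\cdot B+u\cdot B$, and use \eqref{W2} with the field $B$ for both solutions. This gives
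\begin{align*}
F(t)\le\int_0^t\Big\{&-\int|v|^2-\int v\cdot(B+\nabla p^*)-\int(\chi-\chi^*)(\partial_t+B\cdot\nabla)q^*\\
&-\int\nu\cdot\mathsf S\nu\,dV+\int_{\partial\Omega^*}n\cdot\mathsf Sn\Big\}.
\end{align*}
Put $Y=2\mathsf S\xi-(\xi\cdot\mathsf S\xi)\xi$. Then
\[
\nu\cdot\mathsf S\nu-Y\cdot\nu=(\nu-\xi)\cdot\mathsf S(\nu-\xi)-(\xi\cdot\mathsf S\xi)(1-\xi\cdot\nu)=O(1-\xi\cdot\nu).
\]
So by \eqref{W1}, the last two terms in the braces equal $-\int(\chi-\chi^*)\dv Y+O(R)$.

Let $\alpha$ be arc length on $\partial\Omega^*$, and let $\mathbf t$ be the unit tangent. A curve transported by a divergence-free field satisfies
\[
(\partial_t+B\cdot\nabla)\kappa=-2\partial_\alpha(\mathbf t\cdot\mathsf Sn)-n\cdot(\partial_n\mathsf S)n-\kappa\,n\cdot\mathsf Sn .
\]
On $\partial\Omega^*$ the right-hand side equals $-\dv Y$, and $\kappa=q^*$. Hence the smooth bounded function $(\partial_t+B\cdot\nabla)q^*+\dv Y$ vanishes on $\partial\Omega^*$. Its integral against $\chi-\chi^*$ is therefore $O(Z)$.

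Finally, $B+\nabla p^*=0$ in $\Omega^*$, so $\int\chi|B+\nabla p^*|^2\le CZ$. Using $v=\chi v$ and \eqref{RF}, we arrive at
\begin{equation}\label{rel}
R(t)+\frac12\int_0^t\|v\|_{L^2}^2\le CZ(t)+C\int_0^t(R+Z)\qquad\text{for almost every }t .
\end{equation}

\noindent
\textbf{Step 3: Conclusion.}
Let $\Theta(t)=\int_0^t(R+Z+\|v\|_{L^2}^2)$, and let $t_0$ be the last time at which $\Theta$ vanishes. Suppose that $t_0<T$. By \eqref{ZN} and \eqref{rel}, for almost every $t>t_0$,
\[
R\le C(\Theta+\sqrt\Theta),\qquad N^2\le C(t-t_0)\int_{t_0}^t\|v\|^2_{L^2}.
\]
In particular $R$ is small for $t$ close to $t_0$. So Lemma \ref{interp} gives
\[
Z\le Cb^2R+C_b(R^2+N^2).
\]
We first choose $b$ small and then $t-t_0$ small. Then the term $CZ(t)$ in \eqref{rel} can be absorbed, and we find
\[
R(t)+Z(t)+\int_{t_0}^t\|v\|_{L^2}^2\le C\int_{t_0}^t(R+Z).
\]
By Gronwall's inequality, $\Theta$ vanishes beyond $t_0$. This contradicts the choice of $t_0$.

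Thus $\chi=\chi^*$, $u=\chi^*B$ and $R=0$ on $[0,T]$. The last identity and \eqref{W1} show that $V_t$ is the length measure on $\partial\Omega^*(t)$, with $\nu=n$.\qed

\section{Appendix}

\subsection{Small initial data}

Global existence for small data is due to Dong and Kwon \cite{DK}. We give a short proof of the periodic statement that we need.

\begin{lemma}\label{sd}
There is $\delta_2=\delta_2(\varrho)>0$ with the following property. If $\int_\T f_0=0$ and $\|f_0\|_{H^2}\le\delta_2$, then \eqref{graph} has a solution
\[
f\in C([0,\infty);H^2)\cap C^\infty((0,\infty)\times\T),\qquad f(0)=f_0 .
\]
It satisfies $|f|\le1$, and $\|f(t)\|_{H^k}\le C_ke^{-t}$ for $t\ge1$.
\end{lemma}

\begin{proof}
Flatten the domain by the map $(x,y)\mapsto(x,y+e^{y|D|}f)$. The Laplace equation becomes
\[
\dv((\Id+\mathsf Q(f))\nabla\phi)=0\qquad\text{in }E_\infty .
\]
The map $f\mapsto\mathsf Q(f)$ is analytic from a small ball of mean zero functions in $H^2$ to $H^{3/2}(E_\infty)$, and $\mathsf Q(0)=0$. Functions in $H^{3/2}(E_\infty)$ are multipliers on $H^1(E_\infty)$. So for boundary values in $H^{3/2}$, a Neumann series gives $\nabla\phi\in H^1$. Hence $f\mapsto G(f)\in\mathcal L(H^{3/2},H^{1/2})$ is analytic near zero, and $G(0)=|D|$.

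Let $X$ be the space of mean zero functions with
\[
e^tf\in L^2(\R_+;H^{7/2}),\qquad e^t\partial_tf\in L^2(\R_+;H^{1/2}).
\]
For $f\in X$ we have $e^tf\in C_b([0,\infty);H^2)$. Consider the map that sends $f$ to the pair formed by the left-hand side of \eqref{graph} and by $f(0)$. By the tame product estimate in $H^{5/2}$, it is analytic near $0\in X$, with values in the mean zero elements of $e^{-t}L^2(\R_+;H^{1/2})\times H^2$. Its derivative at zero is
\[
f\mapsto\big((\partial_t+|D|^3+\varrho|D|)f,\ f(0)\big),
\]
which is an isomorphism. The inverse function theorem gives a solution with $\|f\|_X\le C\|f_0\|_{H^2}$. The same argument without the weight $e^t$ shows that small solutions are unique.

For smoothness we use Angenent's parameter argument \cite{Ang}. The function $f(at,x+bt)$ solves an equation that depends analytically on $(a,b)$. By the implicit function theorem and uniqueness, it depends analytically on $(a,b)$ near $(1,0)$, as an element of $X$. Hence $t^{j+k}\partial_t^j\partial_x^kf\in X$ for all $j,k$, with bounds that depend only on $j$, $k$ and $\varrho$.
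\end{proof}

\subsection{An interpolation inequality}

\begin{lemma}\label{interp}
In the setting of Section \ref{sec4}, for every small $b>0$ there are $c_b,C_b>0$ such that
\[
Z\le Cb^2R+C_b(R^2+N^2)\qquad\text{whenever }R\le c_b .
\]
The constant $C$ does not depend on $b$.
\end{lemma}

\begin{proof}
Let $n_E$ be the normal of $E=E(t)$. By \eqref{W1}, the measure $\mu=(1-\xi\cdot n_E)|\nabla\chi|$ has mass at most $R$.

First consider the two smooth half-cylinders $\{\pm s>b\}$. In each of them, the set $\{\chi\ne\chi^*\}$ has finite measure, and its perimeter is at most $b^{-2}R$. If $c_b$ is small, the relative isoperimetric inequality gives
\[
m_b:=|\{\chi\ne\chi^*\}\cap\{|s|>b\}|\le C_bR^2 .
\]

In the region $\{|s|<2b\}$, use the coordinates $(\alpha,s)$ and set
\[
g(\alpha)=\int_{-2b}^{2b}(\chi-\chi^*)\,ds .
\]
If $\chi(\alpha,\cdot)$ is nonincreasing, then $\int_{-2b}^{2b}|\chi-\chi^*||s|\,ds=g(\alpha)^2/2$. At an upward jump of $\chi(\alpha,\cdot)$ we have $\xi\cdot n_E\le0$. So by slicing, the remaining $\alpha$ form a set of measure at most $CR$. Therefore
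\begin{equation}\label{Zg}
Z\le C\int g^2\,d\alpha+Cb^2R+m_b .
\end{equation}

Split $\partial\Omega^*$ into arcs $I$ of length between $b$ and $2b$. Put $T_I=I\times(-2b,2b)$ and $R_I=\mu(T_I)$. On each slice, the number of downward jumps exceeds the number of upward jumps by at most one. Hence $|\nabla\chi|(T_I)\le C(b+R_I)$. Since $|n_E\cdot\mathbf t|^2\le2(1-\xi\cdot n_E)$, we get
\[
(\operatorname{osc}_Ig)^2\le C\Big(\int_{T_I}|n_E\cdot\mathbf t|\,d|\nabla\chi|\Big)^2\le CR_I(b+R_I).
\]

Next, in the definition of $N$ take the product of a bump function on $I$ and a cutoff in $s$, divided by the Jacobian of the coordinates. Choose the cutoff equal to $1$ for $|s|\le b$ and supported in $|s|<2b$. This shows that a weighted mean of $g$ on $I$ is at most $C_b(N+m_b)$ in absolute value.

Summing over $I$, we obtain $\int g^2\,d\alpha\le Cb^2R+C_b(R^2+N^2)$. Together with \eqref{Zg} this proves the lemma.
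\end{proof}

\end{document}
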